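# The Manin–Peyre conjecture for del Pezzo surfaces of degree 4 and 5 with a conic bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Manin–Peyre conjecture for every smooth del Pezzo surface of degree 4 or 5 with a conic bundle structure, over every number field and for every anticanonical height. We also show that the rational points equidistribute in the Brauer–Manin set. In degree 4 the conjecture was previously known for a single surface over $\mathbb Q$.

## 1. Introduction

Let $k$ be a number field with adele ring $\mathbf A$. Let $X/k$ be a smooth del Pezzo surface of degree 4 or 5, with Picard rank $\rho$, and let $U$ be the complement of its lines. Fix an adelic metric on $\omega_X^{-1}$, with height $H$, and put
$$N_U(B)=\#\{P\in U(k):H(P)\le B\}.$$

We recall the ingredients of the conjectured asymptotic formula [FMT, Pe1]. Normalise Haar measures so that $\mathcal O_v$ and $\mathbf A/k$ have volume 1. The metric gives measures $\tau_v$ on $X(k_v)$. For any large finite set of places $S$, the Tamagawa measure is
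$$\tau=\lim_{t\to1}(t-1)^\rho L_S(t,\operatorname{Pic}\bar X)\prod_{v\in S}\tau_v\prod_{v\notin S}L_v(1,\operatorname{Pic}\bar X)^{-1}\tau_v .$$
Put $\beta=\#H^1(k,\operatorname{Pic}\bar X)$. Let $\mathcal P$ be the polytope of $y\in(\operatorname{Pic}X)^\vee_{\mathbb R}$ that are non-negative on effective classes and satisfy $\langle y,-K_X\rangle=1$. It carries the measure $m$ for which $dm\,d\langle y,-K_X\rangle$ gives $(\operatorname{Pic}X)^\vee$ covolume 1. Put $\alpha=m(\mathcal P)$. Logarithmic heights $h_D$ for a basis of $\operatorname{Pic}X$ define a map $\mathbf h:X(k)\to(\operatorname{Pic}X)^\vee_{\mathbb R}$.

**Theorem 1.** *Suppose that $X$ has a conic bundle structure $\pi:X\to\mathbb P^1_k$. Then*
$$N_U(B)=\bigl(\alpha\beta\,\tau(X(\mathbf A)^{\rm Br})+o(1)\bigr)B(\log B)^{\rho-1}.$$
*More generally, for continuous functions $f$ on $X(\mathbf A)$ and $\phi$ on $(\operatorname{Pic}X)^\vee_{\mathbb R}$,*
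$$\frac1{B(\log B)^{\rho-1}}\sum_{\substack{P\in U(k)\\H(P)\le B}}f(P)\,\phi\Bigl(\frac{\mathbf h(P)}{\log B}\Bigr)\longrightarrow\beta\int_{X(\mathbf A)^{\rm Br}}f\,d\tau\int_{\mathcal P}\phi\,dm.\tag{1.1}$$

The hypothesis holds whenever $X$ contains a conic defined over $k$. The theorem therefore covers all split quartic del Pezzo surfaces. It also covers surfaces that are not $k$-rational and surfaces that fail weak approximation. The distribution of $\mathbf h$ in (1.1) is the one suggested by [Pe2] and [HBL, §2.2].

### Previous results

In degree 4, de la Bretèche and Browning [BB] proved the asymptotic formula for the surface
$$x_0x_1-x_2x_3=x_0^2+x_1^2+x_2^2-x_3^2-2x_4^2=0$$
over $\mathbb Q$. This was the only known case among smooth del Pezzo surfaces of degree at most 4 over number fields; see the introduction of [Ta], which also describes results over function fields. For quartic surfaces with a conic bundle, Browning and Sofos [BS] found the order of magnitude of $N_U(B)$ over $\mathbb Q$. Over number fields, Browning and Swarbrick Jones [BSJ] proved $N_U(B)\ll B^{1+\varepsilon}$, extending work of Salberger. Frei, Loughran and Sofos [FLS] obtained the expected lower bound for $\rho\ge4$.

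In degree 5, the split case is due to de la Bretèche [Br] over $\mathbb Q$ and to Bernert and Derenthal [BD] over number fields; see [Eq] for equidistribution. One non-split surface was treated in [BF]. Heath-Brown and Loughran [HBL] found the order of magnitude for all quintic surfaces with a conic bundle over $\mathbb Q$. They proved the asymptotic formula when the Galois group of the four blown-up points is $A_4$ or $S_4$.

### Method

Heath-Brown [HB] divides the points of a conic into classes, each parametrised by a binary lattice. He shows that the smallest points of a class determine where its asymptotic behaviour begins. We apply an adelic form of this decomposition to the fibres of height $O(\sqrt B)$.

We charge the error in each class to the rational point given by the shortest vector of its lattice. If that point lies in $U$, the bound $N_U(B)\ll B^{1+\varepsilon}$ controls the total error. If it lies on a line, the error is small whenever the class corresponds to an interior point of $\mathcal P$. Proving (1.1), rather than only the asymptotic formula, lets us stay away from the singular fibres and from the boundary of $\mathcal P$.

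The main terms form a divisor sum over a binary form of degree at most 4. We evaluate it using ideas of Daniel [Dan], de la Bretèche and Tenenbaum [BT], and Browning and Sofos [BS]. The Brauer group arises from the signs in the hyperbola method. The remaining points are counted using a second conic bundle in degree 4, following Salberger, and using the map to $\mathbb P^2$ in degree 5, following [HBL].

Besides standard tools, we use the description of the Brauer group of a conic bundle (§3.1) and Sofos's bounds for Hooley's $\Delta$-function (§4).

## 2. Lattice points

Throughout, $S$ consists of the places above a finite set of places of $\mathbb Q$ containing $2$ and $\infty$. It is any sufficiently large such set; in particular $\mathcal O_S$ is principal. Implied constants may depend on $k,X,H,S$, on an arbitrarily small $\varepsilon>0$, and on other data declared fixed.

The absolute values $|\cdot|_v$ are the moduli of Haar measure, $q_v$ is the residue cardinality, and $\|u\|_v=\max_i|u_i|_v$. Put
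$$\nu=[k:\mathbb Q],\qquad k_S=\prod_{v\in S}k_v,\qquad |t|=\prod_{v\in S}|t_v|_v,\qquad\|u\|=\prod_{v\in S}\|u_v\|_v .$$
For $R>0$, let $[R]\in k_S^\times$ be $R^{1/\nu}$ at archimedean places and 1 elsewhere. Write $\zeta_S$ for the zeta function of $\mathcal O_S$ and $\zeta_S^*$ for its residue at 1. A *unit* is an element of $\mathcal O_S^\times$. We write $N$ for the absolute norm and $d(\cdot)$ for the divisor function.

A family of subsets of $k_S^j$ is *tame* if its members lie in a fixed compact set, are invariant under a fixed open subgroup of the non-archimedean factor, and have semialgebraic archimedean slices of bounded complexity. Davenport's lemma [Dav] applies to such slices. It says that the number of integer points equals the volume, with an error $O(1+V')$, where $V'$ is the largest volume of a projection to a proper coordinate subspace.

The units are discrete and cocompact in $\{|t|=1\}$. Cover the quotient by finitely many small tame sets, remove overlaps, and multiply by all $[R]$. This gives a fundamental domain $\mathcal F$ for the units in $k_S^\times$ such that $\mathcal F\cap\{|t|\le1\}$ is tame. Counting ideals shows that this set has volume $\zeta_S^*$.

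On $\mathbb P^{j-1}$, let $H_0$ be the usual height, let $\sigma_v=dt/\|(1,t)\|_v^j$, and let $\sigma=\prod_{v\in S}\sigma_v$. A *box* is a product $A=\prod_{v\in S}A_v$, where each $A_v$ lies in one of the $j$ standard unit polydiscs and is semialgebraic or compact open, according to $v$. Lift $A$ to $k_S^j$ by making the distinguished coordinates 1, and multiply by $\mathcal F$ to obtain a cone $\mathcal C(A)$. Rational points of $A$ correspond bijectively to primitive $u\in\mathcal O_S^j\cap\mathcal C(A)$, and $H_0(u)=\|u\|$. The part of the cone with $\|u\|\le1$ is tame, and
$$\operatorname{vol}\{u\in\mathcal C(A):\|u\|\le1\}=\zeta_S^*\,\sigma(A)/j.\tag{2.1}$$

A *lattice* in $k_S^2$ is a module $\Lambda=g\mathcal O_S^2$ with $g\in{\rm GL}_2(k_S)$. Put $\det\Lambda=|\det g|$ and $\lambda=\min_{0\ne u\in\Lambda}\|u\|$. Fix $0<\delta\le1/(4\nu)$ and set
$$a=\frac R\lambda,\qquad b=\frac{R\lambda}{\det\Lambda},\qquad{\rm Err}(\Lambda,R)=\min\bigl(a^{2-\delta},\ ab^{1-\delta}+a^{1+\delta}\bigr).$$

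**Lemma 2.1.**

1. *We have $\lambda^2\ll\det\Lambda$. For $\mathcal R$ in a tame family, the number of non-zero points of $\Lambda$ in $[R]\mathcal R$ is $\operatorname{vol}(\mathcal R)R^2/\det\Lambda+O({\rm Err}(\Lambda,R))$.*
2. *If $\Lambda'\subseteq\Lambda$ and $0\ne c\in\mathcal O_S$, then ${\rm Err}(c\Lambda',R)\le|c|^{-1-\delta}{\rm Err}(\Lambda,R)$.*
3. *Up to units, $\Lambda$ has $O(1+R^2/\det\Lambda)$ primitive vectors with $\|u\|\le R$.*

*Proof.* Fix a compact open $\mathcal O_k$-submodule $M$ of the non-archimedean factor that leaves the sets $\mathcal R$ invariant. The points of $\Lambda$ above a coset of $M$ project to a translate of an $\mathcal O_k$-lattice in $\mathbb R^{2\nu}$ of covolume $\det\Lambda/\operatorname{vol}M$. Only $O(1)$ cosets matter.

Multiplication by an integral basis of $\mathcal O_k$ shows that the first $\nu$ successive minima of this lattice are comparable, as are the last $\nu$. By the unit theorem the first are $\asymp\lambda^{1/\nu}$. By Minkowski's second theorem the last are $\asymp(\det\Lambda/\lambda)^{1/\nu}$. Thus $b\ll a$.

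In a reduced basis, each slice of $[R]\mathcal R$ lies in a rectangular region with $\nu$ sides $O(a^{1/\nu})$ and $\nu$ sides $O(b^{1/\nu})$. If $b\ge1$, Davenport's lemma gives the error $O(ab^{1-1/\nu})$. If $b<1$, the main term is $O(ab^{1-\delta})$, while the count is $O(a)$ and vanishes unless $a\gg1$. This proves (1).

Passing to $\Lambda'$ multiplies $\lambda$ by a number between 1 and $[\Lambda:\Lambda']$, so neither $a$ nor $b$ increases. Multiplication by $c$ divides both by $|c|$. This proves (2).

For (3), let $u$ be a shortest vector. If some $u'$ independent of $u$ has $\|u'\|\le R$, then $\det\Lambda\le|\det(u,u')|\ll\lambda R$. Hence $b\gg1$, and the count is $O(ab)$. ∎

Let $K_1,\dots,K_J$ be finite extensions of $k$. An *ideal* of $\prod K_i$ means a tuple $\mathfrak d=(\mathfrak d_i)$ of non-zero integral ideals prime to $S$. Its part above $v$ is $\mathfrak d_v$. Let $\chi=\prod\chi_i$, where $\chi_i$ is trivial for $i\le s$ and is a non-trivial quadratic Hecke character of $K_i$ for $i>s$. Write $L_S^*(1,\chi_i)$ for the residue or the value at 1, respectively.

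**Lemma 2.2.** *Suppose that $\gamma(\mathfrak d)=\prod_{v\notin S}\gamma_v(\mathfrak d_v)$, with $\sum_{\mathfrak d_v}|\gamma_v(\mathfrak d_v)-\chi(\mathfrak d_v)/N\mathfrak d_v|\ll q_v^{-2}$. Let $R\to\infty$, with $W_i\le R^{O(1)}$ for all $i$ and $W_i\ge R^{1/4}$ for $i>s$. Then, uniformly,*
$$\sum_{N\mathfrak d_i\le W_i\ \forall i}\gamma(\mathfrak d)=C(\gamma)\prod_{i\le s}\log^+W_i+o((\log R)^s),$$
*where*
$$C(\gamma)=\prod_iL_S^*(1,\chi_i)\prod_{v\notin S}\frac{\sum_{\mathfrak d_v}\gamma_v(\mathfrak d_v)}{\prod_iL_v(1,\chi_i)}.$$
*Any of the inequalities in the summation may be made strict.*

*Proof.* The function $\gamma$ is the convolution of $\chi/N$ with an absolutely summable function whose sum is the displayed Euler product. The partial sums of $\chi_i/N$ up to $W$ are $L_S^*(1,\chi_i)\log^+W+O(1)$ for $i\le s$. They converge to $L_S^*(1,\chi_i)$ for $i>s$. Apply dominated convergence. ∎

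## 3. The conic bundle

We may assume that $X(\mathbf A)\ne\emptyset$, since otherwise both sides of (1.1) vanish.

### 3.1. The Picard and Brauer groups

There are $n=8-K_X^2\le4$ singular geometric fibres, each a pair of lines. Choose coordinates so that the fibre over $(1:0)$ is smooth. Let $x_0/x_1=\theta_i$, for $1\le i\le J$, be the closed points with singular fibre. Put
$$K_i=k(\theta_i),\qquad n_i=[K_i:k],\qquad G_i(x)=N_{K_i/k}(x_0-\theta_ix_1),\qquad G=\prod G_i.$$
The two components above $\theta_i$ have field of definition $K_i(\sqrt{\alpha_i})$. Let $\chi_i$ be the associated character. Order the points so that $\alpha_i=1$ for $i\le s$ and $\alpha_i$ is a non-square for $i>s$. For $i\le s$, let $D_i$ be one of the two $k$-components of the fibre. Let $F$ be the class of a fibre over a rational point.

The space $\operatorname{Pic}\bar X\otimes\mathbb Q$ has a basis consisting of $K_X$, $F$ and the differences of the components of the singular fibres. Hence
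$$\rho=s+2,\qquad L(t,\operatorname{Pic}\bar X)=\zeta_k(t)^2\prod_iL(t,\chi_i).\tag{3.1}$$
The classes $F,D_1,\dots,D_s$ form a basis of the kernel of $D\mapsto D\cdot F$ on $\operatorname{Pic}X$, and $-K_X\cdot F=2$. If $s<J$, every $D\cdot F$ is even. If $s=J$, the Brauer class of the generic fibre is unramified, hence constant. It is locally trivial, so $\pi$ has a section. Thus, in the coordinates $y_0=\langle y,F\rangle$ and $y_i=\langle y,D_i\rangle$,
$$dm=\iota^{-1}dy_0\cdots dy_s,\qquad\iota=\begin{cases}2&s=J,\\1&s<J.\end{cases}\tag{3.2}$$

Let $\mathcal B$ be the group of subsets $I\subseteq\{s+1,\dots,J\}$ for which $\prod_{i\in I}N_{K_i/k}\alpha_i$ is a square in $k$. By [CS, §11.3], the map
$$I\longmapsto\mathcal A_I=\sum_{i\in I}{\rm cores}_{K_i/k}(\alpha_i,\ x_0/x_1-\theta_i)$$
is a surjection from $\mathcal B$ to $\operatorname{Br}X/\operatorname{Br}k\cong H^1(k,\operatorname{Pic}\bar X)$. Its kernel is generated by $\{s+1,\dots,J\}$. Therefore
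$$\#\mathcal B=2\beta/\iota.\tag{3.3}$$

Take $S$ so large that, outside $S$, the conjugates of all the $\theta_i$ are integral with distinct reductions, the $\alpha_i$ are invertible, the conic bundle has good reduction, and the metric is the model metric.

For primitive $x\in\mathcal O_S^2$ with $G(x)\ne0$, let $\mathfrak n(x)$ be the ideal with components $(x_0-\theta_ix_1)$, with the primes above $S$ removed. It is *admissible*: its prime factors have degree one over $k$ and lie above distinct places. For admissible $\mathfrak d$, the conditions $\mathfrak d_i\mid x_0-\theta_ix_1$ define a lattice $\Lambda_{\mathfrak d}\subseteq\mathcal O_S^2$ of determinant $N\mathfrak d$.

Factor $\mathfrak n=\mathfrak n^+\mathfrak n^-$ according to the sign of $\chi$ on primes. Then
$$r(\mathfrak n):=\sum_{\mathfrak d\mid\mathfrak n}\chi(\mathfrak d)=\begin{cases}d(\mathfrak n^+)&\text{if }\mathfrak n^-\text{ is a square},\\0&\text{otherwise}.\end{cases}$$

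For $x\in k_S^2$ with $G(x)\in k_S^\times$, let $\epsilon_i(x)$ be the product of the Hilbert symbols $(\alpha_i,x_0-\theta_ix_1)_w$ over the places $w$ of $K_i$ above $S$. Put $\epsilon_I=\prod_{i\in I}\epsilon_i$. Hilbert reciprocity and the projection formula give
$$\chi_i(\mathfrak n_i(x))=\epsilon_i(x),\qquad\epsilon_I(tx)=\epsilon_I(x)\prod_{v\in S}\Bigl(\prod_{i\in I}N_{K_i/k}\alpha_i,\ t_v\Bigr)_v,\tag{3.4}$$
where the first identity is for primitive $x\in\mathcal O_S^2$.

For $I\in\mathcal B$, the function $\epsilon_I$ therefore descends to $\mathbb P^1(k_S)$. It is the product over $S$ of the local invariants of $\mathcal A_I$, written as signs. Call a box $V\subset\mathbb P^1(k_S)$ *regular* if the closure of each $V_v$ contains no zero of $G$. Let $V^{\rm Br}$ be its subset on which $\epsilon_I=1$ for all $I\in\mathcal B$.

### 3.2. Parametrising the fibres

Divide the metric on $\omega_X^{-1}$ by the standard metric on $\pi^*\omega_{\mathbb P^1}^{-1}$. This gives metrics on the tangent bundles of the smooth fibres $X_x$, and measures $\tau_{x,v}$. We have
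$$\tau_v=\int\tau_{x,v}\,d\sigma_v(x),\qquad H(P)=H_0(x)^2\prod_v\|\xi\|_v^{-1}\quad(0\ne\xi\in T_PX_x).\tag{3.5}$$
A *chart* at $v$ is a $k_v$-isomorphism $\psi:\mathbb P^1\to X_x$. Its *distortion* is the function $\kappa_\psi=\|\xi\|_v/\|\psi_*\xi\|_v$ on $X_x(k_v)$, where now $\xi$ is tangent to $\mathbb P^1$. Thus $\tau_{x,v}=\kappa_\psi^{-1}\psi_*\sigma_v$. Put
$$\ell_v(x)=1+\log^+\frac{\|x\|_v^n}{|G(x)|_v},\qquad\ell(x)=\prod_{v\in S}\ell_v(x).$$

**Lemma 3.1.** *Let $x\in\mathbb P^1(k_v)$ with $G(x)\ne0$. If $v\notin S$, write $\mathfrak n_v(x)=\mathfrak p^e$.*

1. *Suppose that $v\notin S$, and that $e=0$ or $\chi(\mathfrak p)=-1$. Then $X_x(k_v)\ne\emptyset$ exactly when $e$ is even. In that case some chart has distortion 1.*
2. *Suppose that $v\notin S$, $e>0$ and $\chi(\mathfrak p)=1$. There are a partition $X_x(k_v)=C_0\sqcup\dots\sqcup C_e$ and charts $\psi_j$ with distortion $q_v^{-|j-j'|}$ on $C_{j'}$. The set $\psi_j^{-1}(C_j)$ is the complement of $\mathbf 1_{j>0}+\mathbf 1_{j<e}$ residue discs. If $\mathfrak p$ belongs to $K_i$ with $i\le s$, the points of $C_j$ meet $D_i$ with multiplicity $j$ at $v$.*
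3. *If $v\in S$, then $X_x(k_v)$ is covered by $O(\ell_v(x))$ sets, on each of which some chart has distortion $\asymp1$.*

*Proof.* Use a standard affine coordinate $t$ on the base with $|t(x)|_v\le1$. Over this affine line, $X$ is given by a ternary form $Q_t(z)$ of rank at least two, whose determinant has simple zeros.

If a tangent vector to $Q=0$ at $z$ is represented by $z'$, then $z\times z'=\mu\nabla Q(z)$ for a scalar $\mu$. Give the vector the norm $|\mu|_v/\|z\|_v$. This metric comes from the adjunction isomorphism $\omega_{X/\mathbb P^1}^{-1}\cong\mathcal O(1)$, which also holds along the singular fibres. It equals our metric for $v\notin S$. By compactness it is uniformly comparable to our metric for $v\in S$.

Splitting off a binary form and scaling brings $Q_t$ to the shape
$$q(z_0,z_1)-cz_2^2,$$
where $q=z_0z_1$ or $q$ is anisotropic. For $v\notin S$, this is done over $\mathcal O_v$, with $q$ unimodular and $v(c)=e$. If $e=0$ we may take $q=z_0z_1$. If $e>0$, we do it over $\mathcal O_v[[t-\theta]]$, where $\theta$ is the nearby singular value, and obtain $c=t-\theta$. The form $q$ is then split exactly when $\chi(\mathfrak p)=1$. For $v\in S$, compactness lets us take $q$ from a finite set, with a change of variables and a scaling that are bounded together with their inverses. Then $|c|_v\asymp|G(x)|_v/\|x\|_v^n$.

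Suppose that $q=z_0z_1$. Let $\varpi$ be a uniformiser, or $1/2$ if $v$ is archimedean, and put
$$\psi_j(u)=(\varpi^ju_0^2,\ c\varpi^{-j}u_1^2,\ u_0u_1).$$
Differentiating at $u=(1,u_1)$ gives $\mu=-1$. The distortion is therefore $\|\psi_j(u)\|_v/\|u\|_v^2$, which is 1 if $v\notin S$ and $j=e=0$.

In case (2), define $C_j$ by $\min(v(z_0),e)=j$ for primitive $z$. This minimum is the intersection multiplicity with the component $z_0=t-\theta=0$, which we take to be $D_i$ when $i\le s$. If $v(u_1)=0$ and $v(u_0)=l\ge0$, then $\psi_j(u)$ has valuation $\min(l,e-j)$ and lies in $C_{j+\min(l,e-j)}$. If $v(u_0)=0$ and $v(u_1)=l\ge0$, it has valuation $\min(l,j)$ and lies in $C_{j-\min(l,j)}$. This proves (2).

In case (3), note that $\psi_0(1,u_1)$ and $\psi_j(1,\varpi^ju_1)$ are the same point. Use $j=0$ if $|u_1|_v\le1$ or $|c|_v\ge1$. Otherwise choose $j$ with $|\varpi^j|_v\asymp\max(|u_1|_v^{-1},|c|_v)$, allowing $u_1=\infty$. The distortion at the point is then $\asymp1$, and $O(\ell_v(x))$ values of $j$ occur.

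Finally, suppose that $q$ is anisotropic. For $v\notin S$ its non-zero values have even valuation, so a point can exist only if $e$ is even. Write $c=c_0c_1^2$, where $c_0\in\mathcal O_v^\times$ if $v\notin S$, and $c_0$ lies in a finite set if $v\in S$. The map $z\mapsto(c_1z_0,c_1z_1,z_2)$ identifies the conic $q=c_0z_2^2$ with $X_x$ and preserves $\mu$. On both conics $\|z\|_v\asymp|z_2|_v$, with equality for $v\notin S$. The first conic has good reduction if $v\notin S$ and belongs to a finite set otherwise. This completes (1) and (3). ∎

For $P\in X_x(k)$, the indices $j$ in part (2) define a divisor $\mathfrak d(P)=\prod\mathfrak p^j$ of $\mathfrak n^+(x)$. We call it the *type* of $P$. For two types put ${\rm dist}(\mathfrak d,\mathfrak d')=\prod N\mathfrak p^{|j-j'|}$. If $x$ lies in a fixed regular box, decomposing heights into local terms gives
$$h_{D_i}(P)=\log N\mathfrak d_i(P)+O(1)\qquad(i\le s).\tag{3.6}$$
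Part (1) also shows that each $\mathcal A_I$ with $I\in\mathcal B$ vanishes on $X(k_v)$ for $v\notin S$. Thus an adelic point above a regular box $V$ lies in $X(\mathbf A)^{\rm Br}$ exactly when it lies above $V^{\rm Br}$.

The next lemma is our version of [HB, Theorem 1]. For $\mathfrak d\mid\mathfrak n$, put $c_{\mathfrak p}=\mathbf 1_{\mathfrak p\mid\mathfrak d}+\mathbf 1_{\mathfrak p\mathfrak d\mid\mathfrak n}$.

**Lemma 3.2.** *Let $x\in\mathbb P^1(k)$, with $G(x)\ne0$ and $\mathfrak n^-(x)$ a square, and let $\mathfrak d\mid\mathfrak n^+(x)$. Suppose that charts $\psi_v$ are given for $v\in S$, and let $\kappa$ be the product of their distortions. There is a lattice $\Lambda$ of determinant 1 such that $u\mapsto P=(\psi_v(u_v))_{v\in S}$ is a bijection from its primitive vectors modulo units to $X_x(k)$. Moreover,*
$$H(P)=\frac{\kappa(P)H_0(x)^2\|u\|^2}{{\rm dist}(\mathfrak d,\mathfrak d(P))}.\tag{3.7}$$
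*The point $P$ has type $\mathfrak d$ exactly when, for each $\mathfrak p\mid\mathfrak n^+(x)$, the vector $u$ avoids $c_{\mathfrak p}$ specified sublattices of index $N\mathfrak p$.*

*Proof.* For $v\notin S$, take the chart $\psi_v$ of Lemma 3.1 corresponding to $\mathfrak d$. By Hasse–Minkowski there is a $k$-isomorphism $\psi:\mathbb P^1\to X_x$. The elements $g_v=\psi_v^{-1}\psi$ lie in ${\rm PGL}_2(\mathcal O_v)$ for almost all $v$. Since $\mathcal O_S$ is principal, we can change $\psi$ so that this holds for all $v\notin S$.

Lift $(g_v)_{v\in S}$ to $g\in{\rm GL}_2(k_S)$ with $|\det g|=1$, and put $\Lambda=g\mathcal O_S^2$. The distortion of $g_v$ at $u$ is $\|g_vu\|_v^2/(|\det g_v|_v\|u\|_v^2)$. Multiplying over all $v$ and using (3.5) and Lemma 3.1 gives the assertions. ∎

## 4. Upper bounds

Sums over $x\in\mathbb P^1(k)$ will omit the zeros of $G$. The next lemma follows the method of Erdős, Shiu, and Nair–Tenenbaum [NT].

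**Lemma 4.1.** *Let $f\ge0$ satisfy $f(1)=1$ and $f(\mathfrak{ab})\le f(\mathfrak a)d(\mathfrak b)^A$ for coprime ideals $\mathfrak a,\mathfrak b$. For $R\ge2$,*
$$\sum_{H_0(x)\le R}\ell(x)^2f(\mathfrak n(x))\ll_A\frac{R^2}{(\log R)^J}\,\Sigma,\qquad\Sigma=\sum_{N\mathfrak a\le R}\frac{\mu^2(\mathfrak a)f(\mathfrak a)}{N\mathfrak a}.$$

*Proof.* It suffices to treat $R/2<H_0(x)\le R$ with $R$ large. Choose representatives in $\mathcal O_k^2$, primitive over $\mathcal O_S$, of Euclidean size $\asymp R^{1/\nu}$ at each archimedean place and of size $\asymp1$ at the other places of $S$.

Let $Q\asymp R^{1/(4\nu)}$ be a power of the product of the rational primes below $S$. Cut the surrounding region into cubes of side $R^{1/(2\nu)}$, and these into residue classes modulo $Q$. This gives $O(R^{3/2})$ *blocks*, each containing $\asymp R^{1/2}$ vectors.

The product formula gives $\ell_v(x)\ll\log R$. If $\ell_v(x)\ge j$ with $j$ large, the whole block of $x$ lies within $O(e^{-cj})$ of a zero of $G$ in $\mathbb P^1(k_v)$, for a fixed $c>0$. The proportion of such blocks decays exponentially in $j$. Hence the maxima of $\ell^2$ on the blocks sum to $O(R^{3/2})$. It remains to bound the sum of $f(\mathfrak n(x))$ on one block by $O(R^{1/2}(\log R)^{-J}\Sigma)$.

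A block is equidistributed modulo any ideal prime to $S$, with error $O(R^{1/2-1/(4\nu)})$ per class. Let $Z$ be a sufficiently small fixed power of $R$. Take an admissible $\mathfrak a$ with $N\mathfrak a\le Z$, and take $1\le z\le Z$. Consider the $x$ in the block such that $\mathfrak a\mid\mathfrak n(x)$ and every prime factor of $\mathfrak n(x)$ of norm less than $z$ divides $\mathfrak a$. By the upper bound sieve and the prime ideal theorem, their number is
$$\ll\frac{R^{1/2}h(\mathfrak a)}{N\mathfrak a\,(\log2z)^J},\qquad h(\mathfrak a)=\prod_{\mathfrak p\mid\mathfrak a}(1+C/N\mathfrak p),\tag{4.1}$$
for a constant $C$.

We also need the following estimate. If $0\le t\le\min(1/4,A'/\log z)$, then
$$\sum_{\substack{N\mathfrak a\le Z\\\mathfrak p\mid\mathfrak a\Rightarrow N\mathfrak p\le z}}f(\mathfrak a)h(\mathfrak a)N\mathfrak a^{t-1}\ll_{A,A'}\Sigma.\tag{4.2}$$
Indeed, $h(\mathfrak a)N\mathfrak a^t=\sum g(\mathfrak c)$, summed over coprime factorisations $\mathfrak a=\mathfrak a'\mathfrak c$ with $\mathfrak a'$ squarefree. Here $g$ is multiplicative, $0\le g(\mathfrak p)\ll N\mathfrak p^{-1}+\log N\mathfrak p/\log z$, and $0\le g(\mathfrak p^e)\ll N\mathfrak p^{e/4}$. So the left side of (4.2) is at most $\Sigma\sum_{\mathfrak c}d(\mathfrak c)^Ag(\mathfrak c)/N\mathfrak c\ll\Sigma$.

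List the exact prime power factors of $\mathfrak n(x)$ in order of the norms of their primes. Let $\mathfrak a$ be the longest initial product of norm at most $Z$, and let $\mathfrak b$ be the rest. Let $q$ be the least norm of a prime factor of $\mathfrak b$, with $q=\infty$ if $\mathfrak b=1$. There are three cases.

If $q\ge Z^{1/2}$, then $d(\mathfrak b)\ll1$. Apply (4.1) with $z=Z^{1/2}$, and (4.2) with $z=Z$ and $t=0$.

If $q<Z^{1/2}$ and $N\mathfrak a\le Z^{1/2}$, then some $\mathfrak p^e\mid\mathfrak n(x)$ has $e\ge2$ and $Z^{1/2}<N\mathfrak p^e\le Z$. This occurs for a proportion $O(Z^{-1/4})$ of the block, and $f(\mathfrak n(x))\ll R^\varepsilon$.

Otherwise $N\mathfrak a>Z^{1/2}$ and $Z^{1/(u+1)}\le q<Z^{1/u}$ for an integer $2\le u\ll\log R$. Then $d(\mathfrak b)^A\ll\min(e^{C'u},R^\varepsilon)$, with $C'$ depending on $A$. Apply (4.1) with $z=Z^{1/(u+1)}$. Apply (4.2) with $z=Z^{1/u}$, $A'=2C'+2$ and the largest permitted $t$. The contribution is
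$$\ll\frac{R^{1/2}\,\Sigma}{(\log R)^J}\,u^J\min(e^{C'u},R^\varepsilon)\max\bigl(e^{-(C'+1)u},Z^{-1/8}\bigr).$$
Summing over $u$ completes the proof. ∎

For $f=r$ we have $\Sigma\ll(\log R)^{J+s}$, so
$$\sum_{H_0(x)\le R}\ell(x)^2r(\mathfrak n(x))\ll R^2(\log R)^s.\tag{4.3}$$
Fix $C_0>0$ and put
$$\mathcal N_1(B)=\{P\in U(k):H(P)\le B,\ H_0(\pi P)\le C_0\sqrt B\}.$$
By Lemmas 3.1(3), 3.2 and 2.1(3), the fibre over $x$ contains $O(\ell(x)r(\mathfrak n(x))B/H_0(x)^2)$ of these points. Hence
$$\sum_{P\in\mathcal N_1(B)}\ell(\pi P)\ll B(\log B)^{\rho-1}.\tag{4.4}$$

For an ideal $\mathfrak a$ of a number field and a character $\chi'$, define
$$\Delta(\mathfrak a;\chi')=\sup_{u\in\mathbb R,\ 0\le t\le1}\Bigl|\sum_{\mathfrak d\mid\mathfrak a,\ e^u<N\mathfrak d\le e^{u+t}}\chi'(\mathfrak d)\Bigr|.$$

**Theorem (Sofos [So]; see [BS, §2.5]).** *Let $\chi'$ be a non-trivial quadratic Hecke character of a number field. Summing over squarefree ideals composed of primes of absolute degree one,*
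$$\sum_{N\mathfrak a\le R}\frac{\Delta(\mathfrak a;1)}{N\mathfrak a}\ll(\log R)^{1+\varepsilon},\qquad\sum_{N\mathfrak a\le R}\frac{\Delta(\mathfrak a;\chi')^2}{N\mathfrak a}\ll(\log R)^{1+\varepsilon}.$$

For coprime ideals and any character, the triangle inequality gives $\Delta(\mathfrak{ab};\chi')\le\Delta(\mathfrak a;\chi')d(\mathfrak b)$. Since $\sum1/N\mathfrak p$ converges over primes of higher degree, the degree restriction can be dropped. Lemma 4.1 now gives
$$\sum_{H_0(x)\le R}\prod_i\Delta(\mathfrak n_i(x);1)\ll R^2(\log R)^\varepsilon.\tag{4.5}$$
Fix $Y$ and write $\mathfrak n=\mathfrak n'\mathfrak n''$, where $\mathfrak n'$ contains the primes of norm at most $Y$ and $\mathfrak n''$ the others. If $s=0$, we obtain in the same way
$$\sum_{H_0(x)\le R}d(\mathfrak n'(x))^2\prod_i\Delta(\mathfrak n_i''(x);\chi_i)^2\ll_YR^2(\log R)^\varepsilon.\tag{4.6}$$

## 5. The divisor sum

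For admissible $\mathfrak d$, put $p(\mathfrak d)=N\mathfrak d^{-1}\prod_{\mathfrak p\mid\mathfrak d}(1+1/N\mathfrak p)^{-1}$. This is the product of the probabilities that $\mathfrak d_v\mid\mathfrak n_v(x)$ for $x\in\mathbb P^1(k_v)$. Fix a tame family, and let $\mathcal E(\mathfrak d)$ be the supremum over its members $\mathcal R$ of
$$\Bigl|\#\{x\in\Lambda_{\mathfrak d}\cap[R]\mathcal R:\ x\text{ primitive in }\mathcal O_S^2\}-\frac{p(\mathfrak d)}{\zeta_S(2)}\operatorname{vol}(\mathcal R)R^2\Bigr|.$$

**Lemma 5.1.** *If $1\le W_i\ll R^{n_i/2}$ and $W=\prod W_i$, then, summing over admissible ideals,*
$$\sum_{N\mathfrak d_i\le W_i\ \forall i}\mathcal E(\mathfrak d)\ll R^{2-\delta}W^{\delta/2}(\log R)^\varepsilon+R^{2-\delta/3}.$$

*Proof.* Remove primitivity by Möbius inversion. For squarefree $c$ we have $\Lambda_{\mathfrak d}\cap c\mathcal O_S^2=c\Lambda_{\mathfrak d/(\mathfrak d,c)}$. The main terms in Lemma 2.1 sum to the stated main term. Given $c$ and $\mathfrak d/(\mathfrak d,c)$, there are $O(|c|^\varepsilon)$ choices of $\mathfrak d$. By Lemma 2.1(2), it therefore suffices to bound $\sum_{\mathfrak d}{\rm Err}(\Lambda_{\mathfrak d},R)$.

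Write a shortest vector of $\Lambda_{\mathfrak d}$ as $cu$, with $u$ primitive in $\mathcal O_S^2$. Factor $\mathfrak d=\mathfrak d'\mathfrak e$, where $\mathfrak d'$ is the largest divisor with $u\in\Lambda_{\mathfrak d'}$. Then $|c|=N\mathfrak e$, so $\lambda=N\mathfrak e\,\|u\|$. Since $\lambda^2\ll N\mathfrak d$, we have $\|u\|^2\ll N\mathfrak d'$.

Suppose that $G(u)\ne0$. Use ${\rm Err}\le(R/\lambda)^{2-\delta}$. The sum over $\mathfrak e$ converges. Restrict to $W_i'/2<N\mathfrak d_i'\le W_i'$ and put $W'=\prod W_i'$. By (4.5), the contribution is
$$\ll R^{2-\delta}\sum_{H_0(u)\ll\sqrt{W'}}H_0(u)^{\delta-2}\prod_i\Delta(\mathfrak n_i(u);1)\ll R^{2-\delta}W'^{\,\delta/2}(\log R)^\varepsilon.$$
The sum over dyadic $W_i'$ is geometric in each variable.

If $G(u)=0$, then $u$ represents some $\theta_j$ with $n_j=1$, and $\mathfrak d'=\mathfrak d_j$. Now $a\asymp R/N\mathfrak e$ and $b\asymp R/N\mathfrak d_j\gg R^{1/2}$. The second bound in ${\rm Err}$ gives a contribution
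$$\ll\sum_{\mathfrak d_j,\mathfrak e}\Bigl(\frac{R^{2-\delta/2}}{N\mathfrak d_jN\mathfrak e}+\frac{R^{1+\delta}}{N\mathfrak e^{1+\delta}}\Bigr)\ll R^{2-\delta/2+\varepsilon}+R^{3/2+\delta}.\qquad∎$$

Fix a regular box $V$. A *pair* $(x,\mathfrak d)$ consists of $x\in V\cap\mathbb P^1(k)$, with $\mathfrak n^-(x)$ a square, and a divisor $\mathfrak d\mid\mathfrak n^+(x)$. For $1\le Y\le\infty$ put
$$w_Y(\mathfrak n,\mathfrak d)=\prod_{\substack{\chi(\mathfrak p)=1\\N\mathfrak p\le Y}}\Bigl(1-\frac{c_{\mathfrak p}}{N\mathfrak p+1}\Bigr),\qquad y(x,\mathfrak d)=\frac{(\log H_0(x),\log N\mathfrak d_1,\dots,\log N\mathfrak d_s)}{\log B}.$$

Let $\gamma_v(\mathfrak d_v)$ be the mean over $\mathbb P^1(k_v)$ of $\chi(\mathfrak d_v)\mathbf 1_{\mathfrak d_v\mid\mathfrak n_v(x)}w_Y(\mathfrak n_v(x),\mathfrak d_v)$. Then $\gamma_v(1)=1+O(q_v^{-2})$, and $\gamma_v(\mathfrak p)=\chi(\mathfrak p)/q_v+O(q_v^{-2})$ for admissible primes. Also $|\gamma_v(\mathfrak d_v)|\le1/N\mathfrak d_v$. Thus Lemma 2.2 applies to $\gamma=\prod\gamma_v$. Put $C_Y=C(\gamma)$. These estimates are uniform in $Y$, so $C_Y\to C_\infty$.

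By Lemma 3.1, for $v\notin S$,
$$\tau_{x,v}(X_x(k_v))=(1+q_v^{-1})\sum_{\mathfrak d_v\mid\mathfrak n_v(x)}\chi(\mathfrak d_v)w_\infty(\mathfrak n_v(x),\mathfrak d_v).$$
So for $Y=\infty$ we have $\sum_{\mathfrak d_v}\gamma_v(\mathfrak d_v)=(1+q_v^{-1})^{-2}\tau_v(X(k_v))$. Define $\tau^S$ so that $\tau$ projects to $\tau^S\prod_{v\in S}\tau_v$ on $X(k_S)$. Then (3.1) gives
$$\bigl(\zeta_S^*/\zeta_S(2)\bigr)^2C_\infty=\tau^S.\tag{5.1}$$

**Proposition 5.2.** *Let $\mathcal Q=\{y_0\ge0,\ 0\le y_i\le n_iy_0\ (1\le i\le s)\}$. For $1\le Y\le\infty$ and $\phi\in C_c(\mathbb R^{s+1})$,*
$$\frac1{(\log B)^{s+1}}\sum_{(x,\mathfrak d)}\frac{w_Y(\mathfrak n(x),\mathfrak d)}{H_0(x)^2}\phi(y(x,\mathfrak d))\longrightarrow\#\mathcal B\,\frac{\zeta_S^*C_Y}{\zeta_S(2)}\,\sigma(V^{\rm Br})\int_{\mathcal Q}\phi\,dy.$$

*Proof.* Fix $1<\vartheta\le2$ and $b_1,\dots,b_s>0$. Put $\mathcal R=\{x\in\mathcal C(V):1<\|x\|\le\vartheta\}$ and $\mathcal L=\log R$. Consider
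$$\mathcal S(R)=\sum_{\substack{x\in[R]\mathcal R\\\text{primitive}}}\ \sum_{\substack{\mathfrak d\mid\mathfrak n(x)\\N\mathfrak d_i\le R^{b_i}\ (i\le s)}}\chi(\mathfrak d)w_Y(\mathfrak n(x),\mathfrak d).$$
Summing first over $\mathfrak d^-$ shows that this is the sum of $w_Y$ over the pairs in the indicated range. We claim that
$$\frac{\mathcal S(R)}{R^2\mathcal L^s}\longrightarrow\frac{C_Y}{\zeta_S(2)}\prod_{i\le s}\min(b_i,n_i)\int_{\mathcal R}\prod_{i>s}(1+\epsilon_i(x))\,dx.\tag{5.2}$$

*Step 1: reduction to finite $Y$.* We have
$$0\le w_Y-w_\infty\le\frac2Y\prod_{\mathfrak p\mid\mathfrak n,\ N\mathfrak p>Y}(1+Y/N\mathfrak p).$$
Apply Lemma 4.1 with $A=2$ to $r$ times this product. The sums for $Y$ and $\infty$ differ by $O(R^2\mathcal L^s/Y)$, uniformly in $Y$. So we may assume that $Y$ is finite.

*Step 2: central divisors.* On $[R]\mathcal R$ we have $N\mathfrak n_i(x)=|G_i(x)|\asymp R^{n_i}$. Put $T=\mathcal L^{1/500}$. Call $\mathfrak d\mid\mathfrak n$ *central* if, for every $i$, both $N\mathfrak d_i$ and $N(\mathfrak n_i/\mathfrak d_i)$ exceed $R^{n_i/2}/T$. We show that central divisors contribute $o(R^2\mathcal L^s)$.

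If $s\ge1$, this follows from (4.5), which gives the bound $O(R^2\mathcal L^\varepsilon(\log T)^J)$.

Let $s=0$. For each $x$ the central sum is
$$\ll(\log T)^Jd(\mathfrak n')\prod_i\Delta(\mathfrak n_i'';\chi_i).$$
By (4.6) and Cauchy's inequality, it is enough to show that only $O(R^2\mathcal L^{-1/60})$ points $x$ have a central divisor.

Put $\omega^*(\mathfrak a)=\sum_{\mathfrak p}\min(v_{\mathfrak p}(\mathfrak a),2)$. Apply Lemma 4.1 to $(3/2)^{\omega^*(\mathfrak a_1)}$. The number of $x$ with $\omega^*(\mathfrak n_1(x))>\frac32\log\mathcal L$ is
$$\ll R^2\mathcal L^{\frac12-\frac32\log\frac32}\ll R^2\mathcal L^{-1/10}.$$
For any other $x$ with a central divisor $\mathfrak d$, we may replace $\mathfrak d$ by $\mathfrak n/\mathfrak d$ if necessary, so that $\omega(\mathfrak d_1)\le\frac34\log\mathcal L$. The standard bound $\sum_{N\mathfrak a\le W}(3/4)^{\omega(\mathfrak a)}\ll W(\log W)^{-1/4}$ in $K_1$ shows that the number of possible $\mathfrak d$ is
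$$\ll R^{n/2}T^J\mathcal L^{\frac34\log\frac43-\frac14}\ll R^{n/2}T^J\mathcal L^{-1/30}.$$
By Lemma 2.1(3), each occurs for $O(1+R^2/N\mathfrak d)=O(R^{2-n/2}T^J)$ points $x$; here we use $n\le4$. The total is $O(R^2T^8\mathcal L^{-1/30})=O(R^2\mathcal L^{-1/60})$, as required.

*Step 3: the other divisors.* Let $I$ be the set of $i$ with $N\mathfrak d_i>|G_i(x)|^{1/2}$. For $i\in I$, replace $\mathfrak d_i$ by $\mathfrak n_i/\mathfrak d_i$. This preserves $w_Y$, and by (3.4) it multiplies $\chi(\mathfrak d)$ by $\epsilon_I(x)$. The new conditions are:

- $N\mathfrak d_i\le|G_i(x)|^{1/2}$ for all $i$, strictly if $i\in I$;
- for $i\le s$, $N\mathfrak d_i\le R^{b_i}$ if $i\notin I$, and $N\mathfrak d_i\ge|G_i(x)|R^{-b_i}$ if $i\in I$;
- $N\mathfrak d_i\le R^{n_i/2}/T$ for at least one $i$.

For given $I$, $\mathfrak d$ and value of $\epsilon_I$, these conditions restrict $[R]^{-1}x$ to a member of a fixed tame family. Expanding $w_Y$ writes $\mathbf 1_{\mathfrak d\mid\mathfrak n}w_Y$ as a bounded linear combination of the functions $\mathbf 1_{\mathfrak{cd}\mid\mathfrak n}$, with $\mathfrak c$ in a fixed finite set. Lemma 5.1 therefore applies with $W\ll R^2/T$. Up to $o(R^2)$, the non-central sum equals
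$$\frac1{\zeta_S(2)}\sum_I\int_{[R]\mathcal R}\epsilon_I(x)\sum_{\mathfrak d}\gamma(\mathfrak d)\,dx,$$
where $\mathfrak d$ satisfies the three conditions.

Dropping the third condition adds a sum over a product of intervals whose endpoints are $R^{n_i/2+o(1)}$. By Lemma 2.2, that sum is $o(\mathcal L^s)$. Now apply Lemma 2.2 to what remains. For $i\le s$, the ranges for $i\in I$ and $i\notin I$ have total logarithmic length $\min(b_i,n_i)\mathcal L+O(1)$. For $i>s$, the two choices give the factor $1+\epsilon_i(x)$. This proves (5.2).

*Step 4: the signs.* Let $I\subseteq\{s+1,\dots,J\}$ with $I\notin\mathcal B$. The character of $t$ in (3.4) is trivial on units and on every $[R]$. It is non-trivial, because it comes from a quadratic extension unramified outside $S$ and $\mathcal O_S$ is principal. Integrating over the scalar variable gives $\int_{\mathcal R}\epsilon_I=0$.

The remaining $\epsilon_I$ sum to $\#\mathcal B$ times the indicator function of $V^{\rm Br}$. By (2.1), the integral in (5.2) is
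$$\tfrac12(\vartheta^2-1)\,\#\mathcal B\,\zeta_S^*\,\sigma(V^{\rm Br}).$$

The weights of the pairs are non-negative. So (5.2) gives weak convergence of the distribution of $(\log N\mathfrak d_i/\log R)_{i\le s}$ to a multiple of Lebesgue measure on $\prod_{i\le s}[0,n_i]$. Sum over $R=\vartheta^j$, using $R^2<H_0(x)^2\le\vartheta^2R^2$. Let $B\to\infty$ and then $\vartheta\to1$. Since $(\vartheta^2-1)/(2\log\vartheta)\to1$, the proposition follows. ∎

## 6. The fibres of height $O(\sqrt B)$

Put $\mathcal P_1=\mathcal P\cap\{y_0\le1/2\}$.

**Proposition 6.1.** *Assume that*
$$N_U(B)\ll B^{1+\varepsilon}.\tag{6.1}$$
*Then (1.1) holds with the sum restricted to $\mathcal N_1(B)$ and with $\mathcal P$ replaced by $\mathcal P_1$.*

We verify (6.1) in §§7–8, without using this proposition.

*Proof.* The effective cone is generated by sums of Galois orbits of lines, whose heights are bounded below on $U(k)$. So $\mathbf h(P)$ lies within $O(1)$ of the dual cone, and $\mathbf h(P)/\log B$ is bounded. By (6.1), points with $H(P)\le B^{1-\eta}$ are negligible for every $\eta>0$. Thus every limiting distribution of $\mathbf h(P)/\log B$ on $\mathcal N_1(B)$ is supported on $\mathcal P_1$. We may therefore take $\phi$ to be a function of $(y_0,\dots,y_s)$.

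*Step 1: localisation.* We may assume that $f$ depends only on the places in $S$. By (4.4), no limit measure charges the set where some component $P_v$, $v\in S$, lies on a singular fibre. The same is true of $\tau$.

Near any point of a smooth fibre, the implicit function theorem gives a local section. Projection from it gives a continuous family of charts $\psi_{v,x}$. Define a *cell* to be a set
$$\Omega=\{(\psi_{v,x_v}(u_v))_{v\in S}:x\in V,\ u\in A\},$$
where $A$ is a box, $V$ is a regular box, and the charts vary continuously over the closure of $V$. Away from the singular fibres, every point has a neighbourhood that is a finite disjoint union of cells. Cells can be subdivided into arbitrarily small cells. By a partition of unity, it suffices to take $f=\mathbf 1_\Omega$.

The product $\kappa$ of the distortions is continuous and positive on the compact set $\pi^{-1}(\bar V)$. On $\Omega$ we have $\prod_{v\in S}\tau_v=\kappa^{-1}\sigma\otimes\sigma$. Put $H^*=H/\kappa$. We shall prove, for every fixed $C_0>0$, that
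$$\frac1{B(\log B)^{s+1}}\sum_{\substack{P\in U(k)\cap\Omega,\ H^*(P)\le B\\H_0(\pi P)\le C_0\sqrt B}}\phi\Bigl(\frac{\mathbf h(P)}{\log B}\Bigr)\longrightarrow\beta\tau^S\sigma(V^{\rm Br})\sigma(A)\int_{\mathcal P_1}\phi\,dm.\tag{6.2}$$
To deduce the proposition, subdivide $\Omega$ and bound $\kappa$ above and below on each piece. The resulting Riemann sums converge to $\tau^S\int_{V^{\rm Br}\times A}\kappa^{-1}$. This is the Tamagawa measure of the part of $X(\mathbf A)^{\rm Br}$ above $\Omega$.

*Step 2: the boundary.* For a pair $(x,\mathfrak d)$, let $\mathcal M(x,\mathfrak d)$ count the points of $X_x(k)\cap\Omega$ of type $\mathfrak d$ with $H^*\le B$. Points on lines contribute $O(1)$ per fibre, hence $O(B)$ in all, which is negligible. By (3.6) we may replace the sum in (6.2) by
$$\sum_{(x,\mathfrak d):\ H_0(x)\le C_0\sqrt B}\mathcal M(x,\mathfrak d)\,\phi(y(x,\mathfrak d)).$$

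Lemmas 3.2 and 2.1(3) give $\mathcal M(x,\mathfrak d)\ll B/H_0(x)^2$. By Proposition 5.2 with $Y=1$, every limiting distribution of $y$ is bounded by a multiple of Lebesgue measure. It therefore gives no mass to the boundary of $\mathcal P_1$.

We may now assume that $\phi$ is supported in the interior of $\mathcal P_1$, which lies in $\mathcal Q$. There is then $\eta>0$ such that, on its support,
$$y_0\le\tfrac12-\eta,\qquad\langle y,E\rangle\ge\eta\quad\text{for every line }E\text{ defined over }k.\tag{6.3}$$
Here we regard $y$ as a point of the hyperplane $\langle y,-K_X\rangle=1$. Choose $\delta\le\eta/2$.

*Step 3: the main term.* Let $\Lambda$ be the lattice of Lemma 3.2, and put $R=\sqrt B/H_0(x)$. Treat the conditions at primes of $\mathfrak n^+$ by inclusion–exclusion, which involves at most $4^{\omega(\mathfrak n)}\ll B^\varepsilon$ sublattices. Treat primitivity at the other places by Möbius inversion. Lemma 2.1 and (2.1) give
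$$\mathcal M(x,\mathfrak d)=\frac{\zeta_S^*\,\sigma(A)}{2\zeta_S(2)}\,w_\infty(\mathfrak n(x),\mathfrak d)\,\frac B{H_0(x)^2}+O\bigl(B^\varepsilon{\rm Err}(\Lambda,R)\bigr).$$
By Proposition 5.2 and (5.1), the main terms contribute
$$\tfrac12\#\mathcal B\,\tau^S\sigma(V^{\rm Br})\sigma(A)\int\phi\,dy$$
to the limit. By (3.2) and (3.3), this is the right side of (6.2).

*Step 4: the error term.* Let $P_0\in X_x(k)$ correspond to a shortest vector of $\Lambda$. It need not lie in $\Omega$ or have type $\mathfrak d$. By (3.7),
$$H(P_0)\asymp\frac{H_0(x)^2\lambda^2}{{\rm dist}(\mathfrak d,\mathfrak d(P_0))}.\tag{6.4}$$

Suppose first that $P_0$ lies on no line defined over $k$. A line not defined over $k$ has at most one rational point, so $P_0$ lies in $U(k)$ or in a fixed finite set. Since $\lambda\ll1$, (6.3) and (6.4) give $H(P_0)\ll B^{1-2\eta}$. They also give
$${\rm Err}(\Lambda,R)\le(R/\lambda)^{2-\delta}\ll(B/H(P_0))^{1-\delta/2}.$$
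The point $P_0$ determines $x$, so it arises from $O(B^\varepsilon)$ pairs. By (6.1), the total error from these pairs is
$$\ll B^{2\varepsilon}\sum_{H(P_0)\ll B^{1-2\eta}}(B/H(P_0))^{1-\delta/2}\ll B^{1-\eta\delta+3\varepsilon}.$$

Suppose next that $P_0$ lies on a line $E$ defined over $k$. In degrees 4 and 5 the class $-K_X-F$ is nef (see §§7–8), so $E\cdot F\le1$. Since $E$ meets a smooth fibre, it is a section, and $s=J$. Let $D_i'$ be the component of the $i$th singular fibre disjoint from $E$. Its class is $D_i$ or $n_iF-D_i$. Then
$$2E=-K_X-3F+\sum_iD_i',\tag{6.5}$$
as one checks by intersecting with $F$, with $E$, and with the geometric components of the $D_i'$.

On $E$ we have $H(P_0)\asymp H_0(x)$ and $h_{D_i'}(P_0)=O(1)$. With $y=y(x,\mathfrak d)$, equation (3.6) therefore yields
$$\sum_i\langle y,D_i'\rangle\log B\le\sum_i\Bigl|\log\frac{N\mathfrak d_i}{N\mathfrak d_i(P_0)}\Bigr|+O(1)\le\log{\rm dist}(\mathfrak d,\mathfrak d(P_0))+O(1).$$
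Combining this with (6.3), (6.4) and (6.5), we find
$$b^2=R^2\lambda^2\asymp\frac{B\,{\rm dist}(\mathfrak d,\mathfrak d(P_0))}{H_0(x)^3}\gg B^{2\langle y,E\rangle}\ge B^{2\eta}.$$
Since $ab=R^2\le B$, it follows that ${\rm Err}(\Lambda,R)\ll R^2(B^{-\eta\delta}+B^{\delta-\eta})$. By (4.3), the sum of $R^2$ over all pairs in question is $O(B^{1+\varepsilon})$. These errors therefore also total $o(B)$, and (6.2) follows. ∎

## 7. Proof of Theorem 1 in degree 4

The class $F'=-K_X-F$ satisfies $F'^2=0$ and $-K_X\cdot F'=2$. It defines a second conic bundle $\pi':X\to\mathbb P^1_k$, and
$$H(P)\asymp H_0(\pi P)H_0(\pi'P).$$
For large $C_0$, every point counted by $N_U(B)$ lies in $\mathcal N_1(B)$ or in the corresponding set $\mathcal N_1'(B)$ for $\pi'$. Thus (4.4) proves (6.1), and Proposition 6.1 applies to both fibrations.

Since $\langle y,F'\rangle=1-y_0$ on $\mathcal P$, the two polytopes obtained are $\mathcal P\cap\{y_0\le1/2\}$ and $\mathcal P\cap\{y_0\ge1/2\}$. Any limit measure for $\mathcal N_1(B)\cap\mathcal N_1'(B)$ is dominated by two mutually singular measures, so it is zero. Adding the two formulae gives (1.1). ∎

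## 8. Proof of Theorem 1 in degree 5

Here $L=-K_X-F$ defines a morphism $X\to\mathbb P^2$. It is the blow-up of a subscheme $\mathcal Z=\operatorname{Spec}\prod_{j=1}^{\rho-1}k_j$ of degree 4, where the $k_j$ are fields [HBL, §2.1]. Let $E=\sum E_j$ be the exceptional divisor and put $e_j=\langle y,E_j\rangle$. Then
$$-K_X=3L-E,\qquad-2K_X=3F+E,\qquad dm=\tfrac13\prod_jde_j .$$
Also $\beta=1$, and the $L$-function of $\operatorname{Pic}\bar X$ is $\zeta_k\prod_j\zeta_{k_j}$. The remaining part of the polytope is
$$\mathcal P_2=\mathcal P\cap\{y_0\ge\tfrac12\}=\mathcal P\cap\{\textstyle\sum e_j\le\frac12\}.$$

Enlarge $S$ so that the blow-up has good reduction outside $S$. Ideals and admissibility now refer to $\prod k_j$. Identify $P\notin E$ with its image $z\in\mathbb P^2(k)$. The intersection of $z$ with $\mathcal Z$ over $\mathcal O_S$ is given by an admissible ideal $\mathfrak e(z)$.

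For admissible $\mathfrak e$, let $\Gamma_{\mathfrak e}\subseteq\mathcal O_S^3$ consist of the vectors that, for each $\mathfrak p^e\,\|\,\mathfrak e$, are congruent modulo $\mathfrak p^e$ to a multiple of the corresponding point of $\mathcal Z$. It has index $N\mathfrak e^2$, and it contains $c_{\mathfrak e}\mathcal O_S^3$ for some $c_{\mathfrak e}$ with $|c_{\mathfrak e}|=N\mathfrak e$. A primitive vector $z$ lies in it exactly when $\mathfrak e\mid\mathfrak e(z)$.

For $v\in S$, let $\varrho_v(z)\le1$ be the distance from $z$ to $\mathcal Z(k_v)$, measured with $|\cdot|_v$ and taken to be 1 if this set is empty. Put $\varrho=\prod_{v\in S}\varrho_v$. Then $H_E=N\mathfrak e(z)/\varrho(z)$ is a height for $E$, and $H\asymp H_0(z)^3/H_E$. Put
$$\mathcal N_2(B)=\{P\in U(k):H(P)\le B,\ H_E(P)\le C_0\sqrt B\}.$$
Since $H^2\asymp H_0(\pi P)^3H_E$, the sets $\mathcal N_1(B)$ and $\mathcal N_2(B)$ cover all the points counted by $N_U(B)$ when $C_0$ is large.

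*Step 1: an upper bound.* Fix $\mathfrak e(z)=\mathfrak e$, the dyadic sizes of the $\varrho_v$, and the nearest points of $\mathcal Z(k_v)$. Put $W=N\mathfrak e/\varrho\ll\sqrt B$ and $R=(BW)^{1/3}\gg W$. After a bounded linear change of coordinates, the points have representatives in
$$[R](\mathcal K\times t\mathcal K\times t\mathcal K),$$
where $|t_v|_v\asymp\varrho_v$ and $\mathcal K\subset k_S$ is a fixed compact set.

We have $R\varrho\gg N\mathfrak e$. By the unit theorem, after enlarging $\mathcal K$ the displayed set contains a fundamental domain for $c_{\mathfrak e}\mathcal O_S^3$, hence one for $\Gamma_{\mathfrak e}$. Comparing volumes, the number of points is
$$\ll R^3\varrho^2/N\mathfrak e^2=B\varrho/N\mathfrak e.\tag{8.1}$$
Summing gives
$$\sum_{P\in\mathcal N_2(B)}\varrho(P)^{-1/2}\ll B(\log B)^{\rho-1}.\tag{8.2}$$
Together with (4.4), this proves (6.1). So Proposition 6.1 applies. As in §7, it now suffices to prove (1.1) for $\mathcal N_2(B)$ and $\mathcal P_2$.

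*Step 2: localisation.* By (8.2), we may restrict to a box $A\subset\mathbb P^2(k_S)$ whose closure avoids $\mathcal Z$ at each place. Delete the images of the lines from one archimedean factor of $A$. This leaves its measure unchanged and ensures that its rational points lie in $U$.

The Jacobian of the blow-up vanishes to order one along $E$. Hence $\tau_v=N\mathfrak e_v(z)\,\sigma_v$ for $v\notin S$. On $A$, for a continuous positive function $\kappa$, we have
$$H=\kappa H^*,\qquad H^*=H_0(z)^3/N\mathfrak e(z),\qquad\prod_{v\in S}\tau_v=\kappa^{-1}\sigma,$$
and $h_{E_j}=\log N\mathfrak e_j(z)+O(1)$. As in §6, we may count with $H^*$. By (8.1), limiting distributions of $(e_j)$ are bounded by a multiple of Lebesgue measure, and they are supported on $\mathcal P_2$. So we may take $\phi$ supported in the interior of $\mathcal P_2$. Only ideals with $N\mathfrak e\le B^{1/2-\eta}$ then matter, for some fixed $\eta>0$.

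*Step 3: the asymptotic formula.* For such $\mathfrak e$, put $R=(BN\mathfrak e)^{1/3}\ge B^{2\eta/3}N\mathfrak e$. Call $z\in\Gamma_{\mathfrak e}$ *bad* at $v\notin S$ if it is imprimitive at $v$ or if $\mathfrak e_v(z)\ne\mathfrak e_v$. The relative density $b_v$ of bad vectors is $O(q_v^{-1})$ if $v$ lies below $\mathfrak e$, and $O(q_v^{-2})$ otherwise. We must count the vectors in $\Gamma_{\mathfrak e}\cap\mathcal C(A)$ with $\|z\|\le R$ that are nowhere bad. Apply inclusion–exclusion over squarefree ideals $\mathfrak m$ of $\mathcal O_S$.

First let $N\mathfrak m>B^{\eta/3}$, and let $z$ be bad at all $v\mid\mathfrak m$. Write $z=cz'$ with $z'$ primitive. Then $\mathfrak e\mid c\,\mathfrak e(z')$ and
$$H^*(z')\le B\,\frac{N\mathfrak e}{|c|^3N\mathfrak e(z')}.$$
The local factor of this fraction is at most $q_v^{-2v(c)}$, and at most $q_v^{-1}$ if $z$ is bad at $v$. So $H^*(z')\le B/\max(|c|^2,B^{\eta/3})$. Given $z'$ and $c$, there are $O(B^\varepsilon)$ choices of $\mathfrak e$ and $\mathfrak m$. Apply (6.1) and sum over the ideals $(c)$. These terms contribute $O(B^{1-\eta/6+2\varepsilon})$ for all $\mathfrak e$ together.

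Now let $N\mathfrak m\le B^{\eta/3}$. The conditions define a union of residue classes modulo $c_{\mathfrak e}\mathfrak m$, and $R/(N\mathfrak e\,N\mathfrak m)\ge B^{\eta/3}$. Divide by a generator of this modulus lying in $\mathcal F$, and apply Davenport's lemma to each class. By (2.1), the count is
$$\Bigl(\tfrac13\zeta_S^*\sigma(A)+O(B^{-\eta/(3\nu)})\Bigr)\frac{B}{N\mathfrak e}\prod_{v\mid\mathfrak m}b_v.$$
We have $\sum_{\mathfrak m}N\mathfrak m^{1/2}\prod_{v\mid\mathfrak m}b_v\ll B^\varepsilon$. Hence the errors, and the cost of completing the sum over $\mathfrak m$, total $o(B)$ after summation over $\mathfrak e$.

The main term for $\mathfrak e$ is therefore $\frac13\zeta_S^*\sigma(A)B\gamma(\mathfrak e)$, where $\gamma=\prod\gamma_v$ vanishes on non-admissible ideals and otherwise
$$\gamma_v(\mathfrak e_v)=\frac{1-b_v}{N\mathfrak e_v}=(1-q_v^{-1})\,\tau_v\{z:\mathfrak e_v(z)=\mathfrak e_v\}.$$
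Lemma 2.2 applies to the fields $k_j$ with trivial characters, and $\zeta_S^*C(\gamma)=\tau^S$. The limit of the normalised sum is thus
$$\tau^S\sigma(A)\cdot\tfrac13\int\phi\,de=\tau^S\sigma(A)\int_{\mathcal P_2}\phi\,dm,$$
as required. This completes the proof of Theorem 1. ∎

## References

[BB] R. de la Bretèche, T. D. Browning, Manin's conjecture for quartic del Pezzo surfaces with a conic fibration, *Duke Math. J.* 160 (2011), 1–69.

[BD] C. Bernert, U. Derenthal, Points of bounded height on quintic del Pezzo surfaces over number fields, preprint (2024).

[BF] R. de la Bretèche, É. Fouvry, L'éclaté du plan projectif en quatre points dont deux conjugués, *J. reine angew. Math.* 576 (2004).

[Br] R. de la Bretèche, Nombre de points de hauteur bornée sur les surfaces de del Pezzo de degré 5, *Duke Math. J.* 113 (2002).

[BS] T. D. Browning, E. Sofos, Counting rational points on quartic del Pezzo surfaces with a rational conic, *Math. Ann.* 373 (2019), 977–1016.

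[BSJ] T. D. Browning, M. Swarbrick Jones, Counting rational points on del Pezzo surfaces with a conic bundle structure, arXiv:1311.1665.

[BT] R. de la Bretèche, G. Tenenbaum, Sur la conjecture de Manin pour certaines surfaces de Châtelet, *J. Inst. Math. Jussieu* 12 (2013).

[CS] J.-L. Colliot-Thélène, A. N. Skorobogatov, *The Brauer–Grothendieck Group*, Springer, 2021.

[Dan] S. Daniel, On the divisor-sum problem for binary forms, *J. reine angew. Math.* 507 (1999), 107–129.

[Dav] H. Davenport, On a principle of Lipschitz, *J. London Math. Soc.* 26 (1951); corrigendum, 39 (1964).

[Eq] *Equidistribution and the torsor method*, arXiv:2607.14866.

[FLS] C. Frei, D. Loughran, E. Sofos, Rational points of bounded height on general conic bundle surfaces, *Proc. London Math. Soc.* 117 (2018), 407–440.

[FMT] J. Franke, Yu. I. Manin, Y. Tschinkel, Rational points of bounded height on Fano varieties, *Invent. Math.* 95 (1989).

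[HB] D. R. Heath-Brown, The distribution of rational points on conics, arXiv preprint (2022).

[HBL] D. R. Heath-Brown, D. Loughran, Manin's conjecture for quintic del Pezzo surfaces with a conic bundle structure, arXiv:2506.02829.

[NT] M. Nair, G. Tenenbaum, Short sums of certain arithmetic functions, *Acta Math.* 180 (1998).

[Pe1] E. Peyre, Hauteurs et mesures de Tamagawa sur les variétés de Fano, *Duke Math. J.* 79 (1995).

[Pe2] E. Peyre, Beyond heights: slopes and distribution of rational points, in *Arakelov Geometry and Diophantine Applications*, Springer, 2021.

[So] E. Sofos, Twists of Hooley's Δ-function over number fields, arXiv:1609.09002.

[Ta] S. Tanimoto, On Manin's conjecture for quartic del Pezzo fibrations, arXiv:2608.28471.
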